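\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Groups without Banach space approximation properties]
{Examples of groups without Banach space approximation properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newcommand{\IR}{{\mathbb R}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IB}{{\mathbb B}}
\newcommand{\IM}{{\mathbb M}}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
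\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ip}[1]{\langle#1\rangle}
\begin{document}
\begin{abstract}
We show that Ozawa's obstruction to weak amenability already rules out approximate identities that are bounded in the ordinary multiplier norm. Its von Neumann algebra analogue holds under the Banach space bounded approximation property for type I subalgebras, and fails for general amenable ones. We also prove that the reduced C$^*$-algebra of $\SL(3,\IZ)$ does not have Grothendieck's approximation property.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a locally compact group, with Fourier algebra $\cA G$, reduced C$^*$-algebra $C^*_\lambda G$ and von Neumann algebra $\cL G=(\cA G)^*$. Each $\p\in\cA G$ defines a multiplier $m_\p\colon\lambda(g)\mapsto\p(g)\lambda(g)$ on $\cL G$. A net $(\p_n)$ in $\cA G$ tending to $1$ uniformly on compact sets is called a \emph{multiplier bounded approximate identity} if $\sup_n\|m_{\p_n}\|<\infty$. Weak amenability asks for the same bound on the completely bounded norms. Haagerup (\cite{haagerup}) proved that $\SL(2,\IR)\ltimes\IR^2$ has no multiplier bounded approximate identity, but his passage to lattices needs complete boundedness. Extending that work and work of Ozawa--Popa (\cite{op}), Ozawa (\cite{ozawa}) showed that every amenable closed normal subgroup of a weakly amenable group carries a mean invariant under translations and conjugations. Our first result removes complete boundedness from his theorem.

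\begin{thmA}\label{A}
Suppose that a locally compact group $G$ has a multiplier bounded approximate identity. Then, for every amenable closed normal subgroup $N$, the algebra $L^\infty(N)$ has a $G\ltimes N$-invariant state, that is, a state invariant under conjugation by $G$ and left translation by $N$.
\end{thmA}

The main step (Proposition~\ref{proj}) produces a central state from a merely bounded projection. It also shows that a $\mathrm{II}_1$ factor which is complemented in $\IB(\cH)$ as a Banach space is injective.

A Banach space has the \emph{approximation property} (AP) if its identity is a limit of finite-rank operators, uniformly on compact sets. It has the \emph{bounded} or \emph{metric} approximation property (BAP, MAP) if these operators can be taken uniformly bounded or contractive, respectively. Ozawa's second theorem says that the weak$^*$ completely bounded approximation property of a finite von Neumann algebra forces its amenable subalgebras to be weakly compact (see Section~\ref{sec:b} for the term). The later extensions \cite{pv,bhv} also assume complete boundedness. We prove the following.

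\begin{thmA}\label{B}
\textup{(1)} If the predual of a finite von Neumann algebra $M$ has the BAP, then all type $\mathrm{I}$ von Neumann subalgebras of $M$ are weakly compact in $M$.

\textup{(2)} If $G$ is discrete and $C^*_\lambda G$ or $\cA G$ has the BAP, then $\ell^\infty(N)$ has a $G\ltimes N$-invariant state for every abelian normal subgroup $N$.
\end{thmA}

Thus $C^*_\lambda G$ and $\cA G$ fail the BAP when $G$ is $\SL(2,\IZ)\ltimes\IZ^2$ or a non-trivial wreath product by a non-amenable group. We know of no earlier example of a discrete group with either failure. Since $C^*_\lambda(\SL(2,\IZ)\ltimes\IZ^2)$ has the AP by \cite{hk}, boundedness is needed in (2). Moreover, ``type I'' cannot be replaced by ``amenable'' in (1).

\begin{thmA}\label{C}
There are a finitely generated group $G$ and a locally finite normal subgroup $N$ such that $\cA G$ has the MAP, while $\ell^\infty(N)$ has no $G\ltimes N$-invariant state. In particular, the amenable subalgebra $\cL N$ is not weakly compact in $\cL G$.
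\end{thmA}

We have not decided whether the $C^*_\lambda G$ half of Theorem~\ref{B}(2) holds for every amenable $N$. In higher rank, our method needs no bound on the approximating operators at all.

\begin{thmA}\label{D}
For $\G=\SL(3,\IZ)$, neither $C^*_\lambda\G$ nor $\cA\G$ has the AP.
\end{thmA}

Lafforgue--de la Salle (\cite{ls}) proved that $C^*_\lambda\SL(3,\IZ)$ fails the operator space version of the AP. The Banach space version is recorded as an open problem in \cite{dls}.

\section{Preliminary on states and bimodules}
We use two known inequalities. The first is the little Grothendieck inequality of Pisier and Haagerup (\cite{pisier78,haagerup85}): for a bounded linear map $\Phi$ from a C$^*$-algebra into a Hilbert space, there are states $f_1,f_2$ such that
\begin{equation}\label{gt}
\|\Phi(x)\|^2\le\|\Phi\|^2\bigl(f_1(x^*x)+f_2(xx^*)\bigr)\quad\text{for all }x.
\end{equation}
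For the second, let $\cM$ be a von Neumann algebra in standard form (\cite{haagerup75}). We view the standard Hilbert space $L^2(\cM)$ as a bimodule, and write $f^{1/2}$ for the vector of the positive cone representing $f\in\cM_*^+$. The Powers--St{\o}rmer inequality is $\|f^{1/2}-g^{1/2}\|^2\le\|f-g\|$. If $e$ is the support of $(f-g)_-$, then $\|f-g\|=(f-g)(1-2e)$, and the inequality becomes
\begin{equation}\label{ps}
f(e)+g(1-e)\le\ip{f^{1/2},g^{1/2}}.
\end{equation}

\begin{lem}\label{cut}
Let $\xi=f^{1/2}$ with $f\in\cM_*^+$, let $p\in\cM$ be a projection, and let $0<\e\le1$. There is a self-adjoint $y\in\cM$ with
\[
\|p-y\|\le3\e\quad\text{and}\quad\|y\xi\|\le\e^{-1}\|p\xi p\|.
\]
\end{lem}
\begin{proof}
By weak compactness, choose $a\in p\cM$ with $\|a\|\le\e$ minimizing $d=\|(p-a)\xi\|$. We claim that $d\le\|p\xi p\|/(2\e)$. Assume $d>0$, and put $\zeta=d^{-1}(p-a)\xi$ and $\omega(x)=\ip{x\xi,\zeta}$. Then $\omega(x)=\omega(px)$. Minimality gives $\operatorname{Re}\omega(a)=\e\|\omega\|$, so
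\[
|\omega(1)|\geq d+\e\|\omega\|.
\]
We have $|\omega(x)|^2\le f(x^*x)$. By polar decomposition, there is $g\in\cM_*^+$ with $\|g\|\le\|\omega\|^2$ and $|\omega(x)|^2\le g(xx^*)$. Since $\omega(x)=\omega(px)$, we may replace $g$ by $g(p\,\cdot\,p)$, and then $g^{1/2}=pg^{1/2}p$. For the projection $e$ in \eqref{ps},
\[
4d\e\|\omega\|\le|\omega(1)|^2\le2|\omega(e)|^2+2|\omega(1-e)|^2
\le2\ip{\xi,g^{1/2}}\le2\|p\xi p\|\,\|\omega\|.
\]
As $\omega\neq0$, the claim follows. Take $y=(p-a)^*(p-a)=p-a-a^*+a^*a$, and note that $\|y\xi\|\le2d$.
\end{proof}

The next lemma is a bimodule form of Popa's argument in \cite{popa}.

\begin{lem}\label{pave}
Let $Q$ be a finite von Neumann algebra and $\cH$ a normal Hilbert $Q$-bimodule without non-zero central vectors. For every $\xi\in\cH$, the infimum of $\sum_i\|p_i\xi p_i\|^2$ over finite partitions $1=\sum_ip_i$ into projections of $Q$ is zero.
\end{lem}
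\begin{proof}
Let $p\in Q$ be a projection and $0\ne\eta\in p\cH p$. Suppose that $\eta$ is $pQp$-central. Choose a central projection $z$ with $z\eta\ne0$ on which the center-valued trace of $p$ is bounded below. By comparison, $z=\sum_iv_iv_i^*$ for finitely many partial isometries with $v_1=pz$ and $v_i^*v_i\le p$. The vector $\sum_iv_i\eta v_i^*$ is $Q$-central and its compression by $p$ is $z\eta$, a contradiction.

So $p\cH p$ has no non-zero $pQp$-central vector, and the element of minimal norm in the closed convex hull of $\{u\eta u^*:u\in\cU(pQp)\}$ is $0$. Hence $\|u\eta u^*-\eta\|>\|\eta\|$ for some $u$. We may take $u$ with finite spectrum, say with spectral projections $q_j$. The vector $\eta_0=\sum_jq_j\eta q_j$ commutes with $u$ and is orthogonal to $\eta-\eta_0$. Thus $\|\eta\|<2\|\eta-\eta_0\|$ and $\|\eta_0\|^2\le\frac34\|\eta\|^2$. Applying this to each $p_i\xi p_i$ refines any partition to one for which the sum is at most $3/4$ times as large.
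\end{proof}

\section{Proof of Theorem~\ref{A}}
For C$^*$-algebras $A\subset B$, a state $\theta$ on $B$ is \emph{$A$-central} if $\theta(ax)=\theta(xa)$ for $a\in A$ and $x\in B$.

\begin{prop}\label{proj}
Let $A\subset B$ be C$^*$-algebras with a common unit, $Q$ a von Neumann algebra with a faithful normal tracial state $\tau$, and $\pi\colon A\to Q$ a $*$-homomorphism with ultraweakly dense range. If $\pi$ extends to a bounded linear map $\Phi\colon B\to Q$, then $B$ has an $A$-central state which vanishes on $\ker\pi$.
\end{prop}
\begin{proof}
Put $C=\|\Phi\|$ and $\cM=B^{**}$. The normal extension of $\pi$ identifies $Q$ with $A^{**}z\subset\cM$ for a central projection $z$ of $A^{**}$. The normal extension $\Phi\colon\cM\to Q$ has norm $C$ and is the identity on $Q$. Apply \eqref{gt} to $\Phi\colon B\to L^2(Q)$, and let $\xi=(f_1+f_2)^{1/2}\in L^2(\cM)$. By Kaplansky's density theorem,
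\[
\|\Phi(y)\|_2\le C\|y\xi\|\quad\text{for all self-adjoint }y\in\cM.
\]
Given a projection $p\in Q$, take $y$ from Lemma~\ref{cut} with $\e=1/(6C)$. Then
\begin{align*}
\tau(p)=\tau(p\Phi(p))&\le\tau(p)\|\Phi(p-y)\|+\tau(p)^{1/2}\|\Phi(y)\|_2\\
&\le\tfrac12\tau(p)+6C^2\tau(p)^{1/2}\|p\xi p\|.
\end{align*}
It follows that $\sum_i\|p_i\xi p_i\|^2\geq(12C^2)^{-2}$ for every finite partition $z=\sum_ip_i$ in $Q$. By Lemma~\ref{pave}, the $Q$-bimodule $zL^2(\cM)z$ has a central unit vector $\eta$. Since $a\eta=(az)\eta=\eta a$ for $a\in A$, the state $\ip{\,\cdot\,\eta,\eta}$ has the required properties.
\end{proof}

When $A=Q$ is a $\mathrm{II}_1$ factor and $B=\IB(\cH)$, the state obtained is a hypertrace. So a bounded projection onto $Q$ makes $Q$ injective. This was known for completely bounded projections (\cite{cs,pisier95}), and for bounded ones under additional assumptions on $Q$ (\cite{pisier92,hp,cw}).

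\begin{proof}[Proof of Theorem~\ref{A}]
Let $(\p_n)$ be the approximate identity, $C=\sup_n\|m_{\p_n}\|$, and $q\colon G\to H=G/N$ the quotient map. By amenability of $N$, it induces a $*$-homomorphism $q_*\colon C^*_\lambda G\to C^*_\lambda H$. For $u\in\cA H$, the function $\p_n\cdot(u\circ q)$ belongs to $\cA G$, which is an ideal of the Fourier--Stieltjes algebra. As a functional on $C^*_\lambda G$ it equals $u\circ q_*\circ m_{\p_n}$, so its norm is at most $C\|u\|$. Taking adjoints, we get normal maps
\[
\Phi_n\colon\cL G\to\cL H,\qquad\|\Phi_n\|\le C,\qquad
\Phi_n(\lambda(g))=\p_n(g)\lambda_H(q(g)).
\]
Identify $\cL N$ with $\lambda(N)''\subset\cL G$. Let $A$ be the norm-closed span of $\lambda(G)$, and $B$ that of $\bigcup_g\cL N\lambda(g)$. Both are C$^*$-algebras. Since $\Phi_n$ is normal, it maps $\cL N\lambda(g)$ into the scalar multiples of $\lambda_H(q(g))$. Therefore $\Phi_n(B)\subset C^*(\lambda_H(H))$.

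Let $H_d$ denote $H$ with the discrete topology, and put $Q=\cL H_d$. The function $\delta_1$ on $H$ is the pointwise limit of the coefficients $\ip{\lambda_H(\cdot)\xi,\xi}$ of unit vectors with supports shrinking to $1$. Hence it extends to a state on $C^*(\lambda_H(H))$. Its GNS representation is a $*$-homomorphism $\kappa$ into $Q$ with $\kappa(\lambda_H(h))=\lambda_{H_d}(h)$. Let $\Phi\colon B\to Q$ be a point-ultraweak limit point of $(\kappa\circ\Phi_n|_B)$. Then $\Phi(\lambda(g))=\lambda_{H_d}(q(g))$, so $\Phi|_A$ is a $*$-homomorphism with ultraweakly dense range. Proposition~\ref{proj} now gives, by restriction, a state $\theta$ on $\cL N$ such that
\[
\theta\circ\Ad\lambda(g)=\theta\quad(g\in G),\qquad\theta(\lambda(a))=1\quad(a\in N).
\]

Approximate $\theta$ by normal states and pass to convex combinations, as in Day's argument. This yields normal states $\theta_i$ on $\cL N$ with $\|\theta_i\circ\Ad\lambda(g)-\theta_i\|\to0$ and $\theta_i(\lambda(a))\to1$ for all $g$ and $a$. We finish as in \cite{ozawa}. The representation of $\cL N$ on $L^2(N)$ is standard, and the canonical implementation of $\Ad\lambda(g)$ is the unitary $\sigma_g$ induced by conjugation on $N$. So the unit vectors $\zeta_i=\theta_i^{1/2}$ satisfy $\|\sigma_g\zeta_i-\zeta_i\|\to0$, by Powers--St{\o}rmer, and $\|\lambda(a)\zeta_i-\zeta_i\|\to0$. A weak$^*$ limit point of $(|\zeta_i|^2)$ in $L^\infty(N)^*$ is the desired state.
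\end{proof}

\section{Proof of Theorem~\ref{B}}\label{sec:b}
In this section $M$ carries a faithful normal tracial state $\tau$. If a unitary $u\in M$ normalizes a subalgebra $P$, we write $\sigma_u$ for the unitary on $L^2(P)$ induced by $\Ad u$. The group of all such $u$ is $\cN(P)$.

\begin{defn}[\cite{op}]
A von Neumann subalgebra $P$ is \emph{weakly compact} in $M$ if $\tau|_P$ extends to a state on $\IB(L^2(P))$ that is invariant under conjugation by $\cU(P)$ and by $\sigma(\cN(P))$.
\end{defn}

We treat both parts of the theorem together. Let $D=C(X)\subset B\subset M$ be unital C$^*$-subalgebras, and let $\cG\subset\cU(B)$ be a group normalizing $D$. It acts on $X$ by $(uau^*)(t)=a(u^{-1}t)$. We regard $\tau$ also as a Radon measure on $X$, so that $D''=L^\infty(X)$.

\begin{prop}\label{abel}
Assume the following.
\begin{itemize}
\item[(i)] For each $u\in\cG$, the interior of the fixed-point set of $u$ is closed and has the same measure as that set.
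\item[(ii)] There is a net of finite-rank maps $T_n\colon B\to M$ with $\|T_n\|\le C$ and $T_n(x)\to x$ ultraweakly for all $x\in B$.
\end{itemize}
Then there is a positive functional $\omega$ on $\IB(L^2(X))$, invariant under conjugation by $\cU(D)$ and $\sigma(\cG)$, such that $(16C^3)^{-1}\tau\le\omega\le C\tau$ on $L^\infty(X)$.
\end{prop}

The proof combines a row estimate and a column estimate through a geometric mean, an idea we take from \cite{pisier95}. The point is that both estimates follow from boundedness once we localize near the diagonal of $X\times X$.

\begin{proof}
Fix $\e>0$ and non-empty finite sets $S=S^{-1}\subset\cG$, $V\subset\cU(D)$ and $Z\subset L^\infty(X)$, where $Z$ consists of non-zero $\cG$-invariant projections. Take an integer $k\geq2C|S|/\e^2$, and expand the convolution power
\[
\Bigl(\frac12\delta_1+\frac1{2|S|}\sum_{u\in S}\delta_u\Bigr)^{*k}=\sum_im_i\delta_{u_i},\qquad m_i>0.
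\]

\emph{Localization.} By (i), the interior $X_{ij}$ of $\{t:u_i^{-1}t=u_j^{-1}t\}$ is clopen. Let $p_{ij}\in D$ be the indicator of the set of $t$ for which $j$ is the least index with $t\in X_{ij}$, and put $w_i=\sum_jp_{ij}u_j\in B$. Each $p_{ij}u_ju_i^*$ is a unitary of $p_{ij}Bp_{ij}$ commuting with $D$. Hence $w_i$ is a unitary acting on $D$ in the same way as $u_i$. By construction, $1_{X_{ij}}w_i=1_{X_{ij}}w_j$.

Call an open set $U\subset X$ \emph{good} if, for all $i,j$:
\begin{itemize}
\item[(a)] either $u_i^{-1}=u_j^{-1}$ on $U$, or $u_i^{-1}U\cap u_j^{-1}U=\emptyset$;
\item[(b)] either $u_i=u_j$ on $U$, or $u_iU\cap u_jU=\emptyset$;
\item[(c)] every $v\in V$ has oscillation at most $\e$ on $u_iU$.
\end{itemize}
For $a,b\in C_0(U)$, the two alternatives in (a) give $aw_i=aw_j$ and $aw_iw_j^*b=0$, respectively. Those in (b) give $w_ia=w_ja$ and $aw_i^*w_jb=0$.

By (i), almost every point has a good neighborhood. Put $\delta=\frac14\min_{z\in Z}\tau(z)$. By regularity of $\tau$, there are finitely many disjoint good sets $U_l$ and functions $h_l\in C_0(U_l)$ with $0\le h_l\le1$ and $\sum_l\tau(h_l^2)>1-\delta$. Let $\cG$ act diagonally on $X\times X$, and set
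\[
W=\bigcup_lU_l\times U_l,\qquad h=\sum_lh_l\otimes h_l,\qquad f_i=h\cdot(h\circ u_i^{-1}).
\]
Then $f_i$ lies in the algebraic tensor product $D\otimes D$, satisfies $0\le f_i\le1_{W\cap u_iW}$, and has $\int f_i(t,t)\,d\tau(t)>1-2\delta$. For $T=T_n$, define
\[
\mu_i(b\otimes a)=\tau(bT(aw_i)w_i^*)\qquad(b\in L^\infty(X),\ a\in D).
\]
This tends to $\tau(ba)$ along the net. Regarding each $z\in Z$ as a function of the first variable, we can therefore fix $n$ such that
\begin{equation}\label{mass}
|\mu_i(zf_i)|\geq\tau(z)/2\quad\text{for all $i$ and all }z\in Z.
\end{equation}

Since $T$ has finite rank, $\mu_i$ is a finite sum of products of a $\tau$-absolutely continuous measure and a Radon measure. Choose a Radon probability measure $\beta$ on $X$ which dominates the second factors and is quasi-invariant under the countable group generated by $S$. We identify measures on $X\times X$ with their densities for $\tau\times\beta$, and write $u\mu$ for push-forwards. The formula $\pi(u)\nu^{1/2}=(u\nu)^{1/2}$ defines a unitary representation of that group on $L^2(\tau)\otimes L^2(\beta)$. It is the tensor product of $\sigma$ and a representation on $L^2(\beta)$. Put $\mu_i'=u_i^{-1}\mu_i$, so that $\mu_i'(b\otimes a)=\tau(bw_i^*T(w_ia))$, and let
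\[
\nu=1_W\Bigl(\sum_im_i|\mu_i|^2\Bigr)^{1/2},\qquad
\nu'=1_W\Bigl(\sum_im_i|\mu_i'|^2\Bigr)^{1/2}.
\]

\emph{Row and column estimates.} We claim that the first marginals of $\nu$ and $\nu'$ are at most $C\tau$. Fix $U=U_l$, and call $i,j$ equivalent if the first alternative in (a) holds. In that case $\mu_i=\mu_j$ on $U\times U$. Let $I$ be a set of representatives, and $\tilde m_i$ the total weight of the class of $i\in I$. Take $b,a_i\in C_0(U)$ with $\sum_{i\in I}|a_i|^2\le1$. For signs $\epsilon_i$, the elements
\[
x=\sum_{i\in I}\epsilon_ia_iw_i,\qquad y=\sum_{i\in I}\epsilon_i\tilde m_i^{1/2}w_i^*b
\]
satisfy $xx^*=\sum_{i\in I}|a_i|^2$ and $y^*y=|b|^2$. Averaging $\tau(T(x)y)$ over the signs gives
\[
\Bigl|\sum_{i\in I}\tilde m_i^{1/2}\mu_i(b\otimes a_i)\Bigr|\le C\|b\|_1.
\]
Thus $|\sum_{i\in I}\tilde m_i^{1/2}\int a_i(s)\mu_i(t,s)\,d\beta(s)|\le C$ for almost every $t\in U$. The functions $\mu_i(t,\cdot)$ stay in a finite-dimensional subspace of $L^1(\beta)$, so the supremum over $(a_i)$ can be computed on a fixed countable set. That supremum is $\int\nu(t,s)\,d\beta(s)$, which proves the claim for $\nu$. For $\nu'$, argue in the same way with (b) and the elements $x=\sum\epsilon_iw_ia_i$ and $y=\sum\epsilon_i\tilde m_i^{1/2}bw_i^*$.

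\emph{An almost invariant vector.} Let $\eta=\sum_im_i\pi(u_i)(\nu')^{1/2}$. The claim gives
\begin{equation}\label{upper}
\|(b\otimes1)\eta\|^2\le C\|b\|_2^2\qquad(b\in L^\infty(X)).
\end{equation}
On the part of $W\cap u_iW$ where $\mu_i\neq0$, write
\[
|\mu_i|=\Bigl(\frac{|\mu_i|^2}{\nu}\Bigr)^{1/4}
\Bigl(\frac{|\mu_i|^2}{u_i\nu'}\Bigr)^{1/4}\bigl(\nu\cdot u_i\nu'\bigr)^{1/4}.
\]
Apply H\"older's inequality with exponents $4,4,2$ to $\sum_im_i\int_{W\cap u_iW}z|\mu_i|$, and change variables by $u_i$ in the second factor. By \eqref{mass},
\[
\frac{\tau(z)}2\le\Bigl(\int z\nu\Bigr)^{1/4}\Bigl(\int z\nu'\Bigr)^{1/4}\ip{z\eta,\nu^{1/2}}^{1/2}
\le(C\tau(z))^{3/4}\|z\eta\|^{1/2}.
\]
Hence
\begin{equation}\label{lower}
\|z\eta\|^2\geq(16C^3)^{-1}\tau(z)\qquad(z\in Z).
\end{equation}
Next, $\eta=R^k(\nu')^{1/2}$ for the positive contraction $R=\frac12+\frac1{2|S|}\sum_{u\in S}\pi(u)$. Since $(1-R)R^{2k}\le1/(2k)$,
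\[
\sum_{u\in S}\|\pi(u)\eta-\eta\|^2=4|S|\ip{(1-R)\eta,\eta}\le2C|S|/k\le\e^2.
\]
Finally, $\eta$ is supported in $\bigcup_iu_iW$, so (c) gives $\|(v\otimes\bar v)\eta-\eta\|\le C^{1/2}\e$ for $v\in V$.

Let $\omega$ be a weak$^*$ limit point of the functionals $x\mapsto\ip{(x\otimes1)\eta,\eta}$ as $S,V,Z$ increase and $\e\to0$. It has the required invariance. By \eqref{upper}, its restriction to $L^\infty(X)$ has a density $d\le C$. This density is $\cG$-invariant, and \eqref{lower}, applied to its spectral projections, gives $d\geq(16C^3)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
(1) Let $P$ be of type I with center $D$, and take $B=M$ and $\cG=\cN(P)$. The spectrum of $D$ is extremally disconnected and its nowhere dense closed sets are $\tau$-null (\cite[Section III.1]{takesaki}), so (i) holds. The adjoints of the approximating operators on $M_*$ give (ii). Let $\omega$ and $d$ be as above. Then $\omega_0=\omega(d^{-1}\,\cdot\,)$ is a $D$-central, $\sigma(\cG)$-invariant state extending $\tau|_D$.

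Write $P=\bigoplus_k\IM_k\otimes Dz_k$. The projections $z_k$ are $\cG$-invariant. On $\IB(L^2(P))$, define a state by $x\mapsto\sum_k(\mathrm{tr}\otimes\omega_0)(z_kxz_k)$, where $\mathrm{tr}$ is the normalized trace of $\IB(L^2(\IM_k))$. It extends $\tau|_P$. Its $k$-th summand is central for $\IB(L^2(\IM_k))\otimes Dz_k$, which contains the left and right multiplications by $Pz_k$. An automorphism $\alpha$ of $\IM_k\otimes Dz_k$ differs from $\id\otimes\alpha|_{Dz_k}$ by an inner one. Hence the state is invariant under $\cU(P)$ and $\sigma(\cG)$.

(2) Take $M=\cL G$, $B=C^*_\lambda G$, $D=C^*_\lambda N=C(\widehat N)$ and $\cG=\lambda(G)$. Either hypothesis gives (ii). Fixed-point sets are closed subgroups of the compact group $\widehat N$, so they are open or null, and (i) holds. Identify $L^2(\widehat N)$ with $\ell^2(N)$, restrict $\omega$ to $\ell^\infty(N)$, and normalize.
\end{proof}

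\begin{cor}\label{examples}
Let $G$ be $\SL(2,\IZ)\ltimes\IZ^2$, or a wreath product $\Lambda\wr\G$ of discrete groups with $\Lambda\neq\{1\}$ and $\G$ non-amenable. Then $C^*_\lambda G$ and $\cA G$ fail the BAP.
\end{cor}
\begin{proof}
The algebras of a subgroup are complemented in those of $G$, so we may take $\Lambda$ cyclic. In both cases $G$ is then the semidirect product of an infinite abelian group $N$ by a non-amenable group which acts on $N\setminus\{1\}$ with amenable stabilizers. Such an action has no invariant mean. As a translation invariant mean on $N$ vanishes on $\{1\}$, there is no $G\ltimes N$-invariant state on $\ell^\infty(N)$ (cf.\ \cite[Corollary 2.12]{op}).
\end{proof}

\section{Proof of Theorem~\ref{C}}
The norm of a finite-rank map depends only on the operator norm and the $L^1$-norm on finite-dimensional spaces. This makes it stable under small changes of the group, provided that we cut by a projection of almost full trace.

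\begin{lem}\label{stable}
Let $\p$ be a finitely supported function on a discrete group $H$ with $\|m_\p\|\le1$, and let $\e>0$. There is a finite set $\Sigma\subset H$ containing $\supp\p$ with the following property. If a homomorphism $\rho\colon H\to G$ into a discrete group is injective on $\Sigma$, and $\psi=\rho_*\p$ is the push-forward, then there is a projection $p\in\cL G$ such that
\[
\tau(p)>1-\e\quad\text{and}\quad\|m_\psi(x)p\|\le(1+\e)\|x\|\quad(x\in\cL G).
\]
\end{lem}
\begin{proof}
Choose $\delta>0$ with $(1+\delta)^3\le1+\e$. Let $E$ be the space of functions supported on $\supp\p$. For $c\in E$, write $c_H=\lambda_H(c)$ and $c_G=\lambda_G(\rho_*c)$. Both have norm at most $\|c\|_{\ell^1}$. Any prescribed finite number of moments of $c_G^*c_G$ and $c_H^*c_H$ agree once $\Sigma$ is large. So, for continuous $f$, the difference $\tau(f(|c_G|))-\tau(f(|c_H|))$ tends to zero as $\Sigma$ increases, uniformly in $\rho$ and for $c$ in bounded sets.

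Pick $c^1,\ldots,c^r\in E$ with $\|c^l_H\|\le1$ whose convex hull contains $\{c:\|c_H\|\le(1+\delta)^{-1}\}$. For large $\Sigma$ we have $\|c_G\|_1\le(1+\delta)\|c_H\|_1$ on $E$, and the projections $p_l=1_{[0,1+\delta]}(|c^l_G|)$ have trace greater than $1-\e/r$. Put $p=\bigwedge_lp_l$. Then $\tau(p)>1-\e$ and $\|c_Gp\|\le(1+\delta)^2\|c_H\|$ on $E$.

Let $x\in\cL G$ be a contraction. By the $L^1$-estimate and Hahn--Banach, there is $y\in\cL H$ with $\|y\|\le1+\delta$ and $\tau(yc_H^*)=\tau(xc_G^*)$ for all $c\in E$. Then $m_\p(y)=c_H$ and $m_\psi(x)=c_G$ for the same $c\in E$. Hence $\|m_\psi(x)p\|\le(1+\delta)^3$.
\end{proof}

We apply this to a rapidly converging sequence of virtually free groups, in the spirit of the amenable lacunary hyperbolic groups of \cite{oos}. Finitely generated virtually free groups are residually finite. They are also weakly amenable with constant $1$ (\cite[Section 12.3]{bo}), so they carry finitely supported functions $\p$ with $\|m_\p\|\le1$ converging pointwise to $1$.

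\begin{proof}[Proof of Theorem~\ref{C}]
Let $F$ be the free group on $s_1,s_2$, and $W=(\IZ/2)\wr F$, with standard generators $a_g$ $(g\in F)$ of its base group. Let $H_k$ be the multiple HNN extension of the finite group $\bigoplus_{|g|\le k}\ip{a_g}$ with stable letters $s_1,s_2$ and relations $s_ja_gs_j^{-1}=a_{s_jg}$ for $|g|,|s_jg|\le k$. It is virtually free and generated by $a=a_1$, $s_1$ and $s_2$. There are natural surjections $H_k\to H_{k+1}\to W$.

We construct virtually free groups $G_k$ on the same three generators, with generator-preserving surjections $G_k\to G_{k+1}$ and $G_k\to H_k$. Start with $G_0=H_0$, and put $\e_k=2^{-k-1}$. Given $G_k$, choose a finitely supported $\p_k$ on it with $\|m_{\p_k}\|\le1$ and $|\p_k-1|\le\e_k$ on the ball of radius $k$. Take $\Sigma_k$ from Lemma~\ref{stable} for $\p_k$ and $\e_k$, enlarged to contain the image of $\Sigma_{k-1}$ if $k>0$. Choose a finite quotient $Q_k$ of $G_k$ into which $\Sigma_k$ injects, and let $G_{k+1}$ be the image of $G_k$ in $Q_k\times H_{k+1}$.

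Let $G=\varinjlim G_k$, and let $N$ be its normal subgroup generated by $gag^{-1}$, $g\in F$. The elements with $|g|\le k+1$ already generate a finite subgroup of $G_{k+1}$, so $N$ is locally finite. The surjection $G\to W$ maps $N$ onto the base group. A $G\ltimes N$-invariant mean on $N$ would push forward to a mean that is excluded by the proof of Corollary~\ref{examples}. In particular $\cL N$ is not weakly compact, because a state witnessing weak compactness restricts to such a mean on $\ell^\infty(N)$.

Each $\Sigma_k$ injects into $G$. With $\psi_k$ and $p_k$ given by Lemma~\ref{stable}, the maps $T_k(x)=(1+\e_k)^{-1}m_{\psi_k}(x)p_k$ are normal finite-rank contractions on $\cL G$. We have $|\psi_k|\le1$ and $\psi_k\to1$ pointwise, and for $g\in G$,
\[
\bigl|\tau\bigl(\lambda(g)^*(m_{\psi_k}(x)p_k-x)\bigr)\bigr|\le\bigl(\e_k^{1/2}+|\psi_k(g)-1|\bigr)\|x\|.
\]
So the preadjoints of $T_k$ converge in norm to the identity at each element of a dense subspace of $\cA G$, and hence at every element.
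\end{proof}

\section{Proof of Theorem~\ref{D}}
We use the telescoping traces and random signs of Enflo, Davie and Szankowski (\cite{enflo,davie,szankowski}). The chain of averages over root subgroups is borrowed from the work of Oppenheim and de Laat--de la Salle on Banach space actions (\cite{oppenheim,dldls}). The new ingredient is Lemma~\ref{heis}(2), a variant of the row estimate of Section~\ref{sec:b}.

Let $\G=\SL(3,\IZ)$. To $\mu\in\ell^1(\G)$ we attach the element
\[
\tilde\mu=\sum_g\mu(g)\,\lambda(g)\otimes\tau(\,\cdot\,\lambda(g)^*)
\]
of the Banach space projective tensor product of $C^*_\lambda\G$ and $\cA\G$. The dual of this space consists of the bounded maps $T\colon C^*_\lambda\G\to\cL\G$. Thus the norm of $\tilde\mu$ is
\[
\|\mu\|_*=\sup_{\|T\|\le1}\Bigl|\sum_g\mu(g)\p_T(g)\Bigr|,
\qquad\p_T(g)=\tau\bigl(T(\lambda(g))\lambda(g)^*\bigr).
\]
The set of these functions $\p_T$ is stable under left and right translations. Writing convolution as a product, we get $\|\mu\|_*\le\|\mu\|_1$ and $\|\mu'\mu\mu''\|_*\le\|\mu'\|_1\|\mu\|_*\|\mu''\|_1$.

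Fix an even smooth $\psi\colon\IR\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $L\geq2$, let $\gamma_L(n)=L^{-1}\hat\psi(n/L)$. This is the even sequence whose Fourier series is $\psi(L\theta)$ for $|\theta|\le\frac12$. It has sum $1$, and since $\hat\psi$ is a Schwartz function,
\begin{gather*}
\|\gamma_L\|_1=O(1),\qquad\sum_n|n\gamma_L(n)|=O(L),\\
\|\gamma_L\|_\infty=O(1/L),\qquad\|\gamma_L-\delta_1*\gamma_L\|_1=O(1/L).
\end{gather*}
All implied constants depend only on $\psi$. For $g\in\G$ and $l\geq1$, put $g^{[l]}=\sum_n\gamma_{2^l}(n)\delta_{g^n}$.

\begin{lem}\label{heis}
Let $x,y\in\G$ be standard generators of a copy of the integer Heisenberg group, and let $z=[x,y]^{\pm1}$. For positive integers $a,b,l$ and $r=\min\{a,b,l,a+b-l\}$,
\begin{itemize}
\item[(1)] $\|x^{[a]}z^{[l]}y^{[b]}-y^{[b]}z^{[l]}x^{[a]}\|_*=O(2^{a+b-l})$;
\item[(2)] $\|x^{[a]}(z^{[l]}-z^{[l+1]})y^{[b]}\|_*=O(2^{-r/3})$.
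\end{itemize}
\end{lem}
\begin{proof}
As $z^{[l]}=(z^{-1})^{[l]}$, we may assume that $xyx^{-1}=yz$. Then $x^my^n=y^nx^mz^{mn}$, and (1) holds even for the $\ell^1$-norm, by the estimates on $\gamma_L$.

For (2), write $A,B,L,R$ for $2^a,2^b,2^l,2^r$. We may assume that $R$ is large. Put $K=\lfloor R^{2/3}\rfloor$, $q=\lceil9L/B\rceil$, and $g_j=x^{qj}$ for $1\le j\le K$. The definition of $r$ gives
\[
qK\le10R^{-1/3}\min\{A,L\}.
\]
In particular, multiplying $x^{[a]}$ by $K^{-1}\sum_j\delta_{g_j}$ changes it by $O(R^{-1/3})$ in $\ell^1$. So it suffices to prove that
\[
\mu=\frac1K\sum_j\delta_{g_j}F,\qquad F=(z^{[l]}-z^{[l+1]})y^{[b]},
\]
satisfies $\|\mu\|_*=O(R^{-1/3})$.

Identify the C$^*$-algebra of $\Lambda=\ip{y,z}\cong\IZ^2$ with $C(\IR^2/\IZ^2)$, the coordinates $(s,\theta)$ being dual to $(y,z)$. Then $f=\lambda(F)$ is the function $\psi(Bs)(\psi(L\theta)-\psi(2L\theta))$. It has norm at most $1$ and is supported where $|s|\le1/B$ and $1/(4L)\le|\theta|\le1/L$. Let $F_j=\delta_{g_j}F\delta_{g_j^{-1}}$ and $f_j=\lambda(F_j)$, so that $f_j(s,\theta)=f(s+qj\theta,\theta)$. For $\theta$ as above and $1\le d<K$, we have $2/B<|qd\theta|\le1/2$. Hence the $f_j$ have disjoint supports.

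Let $\alpha_t$ denote translation by $t=(s_0,\theta_0)$ on this algebra. Let $\kappa\geq0$ be a Fej\'er kernel in it, with $\tau(\kappa)=1$. For signs $\epsilon_j$, consider
\[
X=\sum_j\epsilon_j\alpha_t(f_j)\lambda(g_j),\qquad
Y=\sum_j\epsilon_j\lambda(g_j)^*\alpha_t(\kappa).
\]
The cosets $g_j^{-1}\Lambda$ are distinct, so
\[
\|Y\|_1\le\Bigl\|\sum_j\epsilon_j\lambda(g_j)^*\alpha_t(\kappa)^{1/2}\Bigr\|_2\,\|\kappa^{1/2}\|_2=K^{1/2}.
\]
The summands of $X$ are contractions with orthogonal left supports, so $\|X\|\le K^{1/2}$. Moreover, $\lambda(g_j)^*\alpha_t(f_j)\lambda(g_j)$ is the translate of $f$ by $(s_0+qj\theta_0,\theta_0)$. If $\dist(qd\theta_0,\IZ)>2/B$ for all $1\le d<K$, the right supports are therefore orthogonal too, and $\|X\|\le1$. The remaining $t$ form a set of measure at most $4K/B$.

Let $\|T\|\le1$. Averaging over the signs removes the cross terms of $K^{-1}\tau(T(X)Y)$. Averaging next over $t$ gives
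\[
\Bigl|\frac1K\sum_j\sum_{n\in\Lambda}F_j(n)\,\tau(\kappa\lambda(n))\,\p_T(ng_j)\Bigr|
\le K^{-1/2}+\frac{4K}B=O(R^{-1/3}).
\]
Along the Fej\'er sequence, $\tau(\kappa\lambda(n))\to1$ boundedly. The left side thus tends to $|\sum_g\mu(g)\p_T(g)|$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
With $e_{ij}$ the elementary matrices, let
\[
\mu_k=e_{12}^{[k]}\,e_{13}^{[3k]}\,e_{23}^{[k]}\;e_{21}^{[k]}\,e_{31}^{[3k]}\,e_{32}^{[k]}.
\]
Any three consecutive matrices here form a triple $x,z,y$ as in Lemma~\ref{heis}. Part (2) of the lemma lets us change an interior exponent one unit at a time. We make the following changes, in order.
\begin{itemize}
\item Raise the exponent of $e_{23}$ to $3k$, raise that of $e_{13}$ to $3k+3$, and lower that of $e_{23}$ to $k+1$.
\item Raise the exponent of $e_{21}$ to $3k$, raise that of $e_{31}$ to $3k+3$, and lower that of $e_{21}$ to $k+1$.
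\item Use part (1) to reverse both halves, reaching
\[
e_{23}^{[k+1]}\,e_{13}^{[3k+3]}\,e_{12}^{[k]}\;e_{32}^{[k]}\,e_{31}^{[3k+3]}\,e_{21}^{[k+1]}.
\]
\item Consecutive triples are again as in the lemma. Raise the exponents of $e_{12}$ and $e_{32}$ to $k+1$, and reverse both halves again.
\end{itemize}
The result is $\mu_{k+1}$. We have used (2) $O(k)$ times, always with $r\geq k-2$, and (1) four times, always with $a+b-l\le-k$. Hence $\|\mu_{k+1}-\mu_k\|_*=O(k2^{-k/3})$. So $(\tilde\mu_k)$ converges to an element $\Theta=\sum_ix_i\otimes\omega_i$, with $x_i\in C^*_\lambda\G$, $\omega_i\in\cA\G$ and $\sum_i\|x_i\|\|\omega_i\|<\infty$.

Each $\mu_k$ has total mass $1$, so $\ip{\Theta,\id}=1$. If $T$ has finite rank, then $\p_T\in\ell^2(\G)$. Indeed, for $T=\omega(\cdot)b$ one has $|\p_T(g)|\le\|\omega\|\,|\tau(b\lambda(g)^*)|$. Since $(\mu_k)$ is bounded in $\ell^1$ and tends to $0$ uniformly, $\ip{\Theta,T}=0$ for such $T$.

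The functional $T\mapsto\sum_i\omega_i(Tx_i)$ on operators on $C^*_\lambda\G$ is continuous for uniform convergence on compact sets, as one sees by rescaling so that $x_i\to0$ and $\sum_i\|\omega_i\|<\infty$. The same is true of $S\mapsto\sum_i\ip{x_i,S\omega_i}$ on operators on $\cA\G$. Both functionals vanish on finite-rank operators and take the value $1$ at the identity. So neither space has the AP.
\end{proof}

\end{document}
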